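\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newenvironment{proof}{\noindent {\bf Proof }}
{\hfill $\bullet$ \vspace{0.25cm}}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\eps{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{rem}{\indent Remark}
\newtheorem{lem}{\indent Lemma}
\newtheorem{defin}{\indent Definition}
\newtheorem{cor}{\indent Corollary}
\newtheorem{ex}{\indent Example}

\title{Finitary coding of random fields: exact entropy cost and
the impossibility of a Borel criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We study finitary codings of finite-valued random fields on $\Z^d$,
  with no restriction on the range of dependence. We prove that a
  field which is a finitary factor of some i.i.d.\ field is a finitary
  factor of every finite-valued i.i.d.\ field of the same entropy.
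  This answers a question of Meyerovitch and Spinka. We then prove
  that the fields admitting a finitary coding form a complete analytic
  set, and that so do the fields finitarily isomorphic to an i.i.d.\
  field. Hence no Borel condition on the finite-dimensional
  distributions characterizes either class, in contrast with
  Ornstein's theory. Finally we construct a nonconstant finitary
  factor of an i.i.d.\ process which has no nonconstant i.i.d.\
  finitary factor. The last two results settle the problems of Austin
  and Gabor on finitary Ornstein theory.
\end{abstract}

\section{Introduction}

In this paper we address two questions about finitary coding. How much
randomness does a finitary coding need? And can one tell from the law
of a field whether a finitary coding exists? We show that the
randomness needed is exactly the entropy of the field, and that the
existence of a coding cannot be expressed by any Borel condition.

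A finitary coding is a perfect simulation procedure which is the same
at all sites. Independent random variables are placed on $\Z^d$, and
each site computes its color after reading a finite, random number of
them. A Borel condition is one that defines a Borel set of probability
measures. Every statement built from the probabilities of cylinder
sets by limits, inequalities and quantifiers over integers is of this
kind. The usual mixing conditions and concentration inequalities are
examples.

Van den Berg and Steif (1999) coded the subcritical Ising model from a
finite-valued source, and showed that phase coexistence prevents a
finitary coding. H\"aggstr\"om and Steif (2000) treated Markov fields
with high noise. Galves, Garcia and L\"ocherbach (2008), whose paper
is our starting point, obtained a coding from a finite-valued source
for particle systems with interactions of infinite range. Further
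sufficient conditions are due to Spinka (2020), Harel and Spinka
(2022) and Faipeur (2026). The best general result on the source is
that of Meyerovitch and Spinka (2024): if a finitary coding exists,
then there is one whose source has entropy at most $h+\eps$, where $h$
is the entropy of the field. They asked whether one can take $\eps=0$.
Our Theorem \ref{theo:entropy} shows that one can.

For codings that are only measurable, the existence question was
solved by Ornstein (1974). The factors of i.i.d.\ processes are the
very weak Bernoulli processes, and in particular they form a Borel set
(Feldman, 1974). For finitary codings, necessary conditions are known,
such as the blowing-up property of Marton and Shields (1994); see also
Chazottes, Gallo and Takahashi (2026). Rudolph (1981) gave an involved
characterization of the processes finitarily isomorphic to an i.i.d.\
process. He asked, and Smorodinsky (1992) conjectured, that these are
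all the finitary factors of i.i.d.\ processes.

Gabor (2019) refuted this conjecture, and closed his paper with three
problems. Two of them, suggested by Austin, ask whether the processes
finitarily isomorphic to a given i.i.d.\ process, and those which
factor finitarily onto it, form Borel sets. Our Theorem
\ref{theo:tree} shows that neither set is Borel, and that the set of
fields having a finitary coding is not Borel either. Thus the very
weak Bernoulli criterion has no finitary counterpart. The remaining
problem asks whether a finitary factor of an i.i.d.\ process can fail
to have any nonconstant i.i.d.\ finitary factor. Theorem
\ref{theo:nofactor} shows that it can.

The proof of Theorem \ref{theo:entropy} combines the partial processes
of Meyerovitch and Spinka (2024) with the marriage lemma of Keane and
Smorodinsky (1979). The new point is that each step changes the
coupling between the field and all the randomness used so far, and in
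this way recovers the entropy wasted at earlier steps. The other two
proofs borrow from Gabor (2019) the idea of triggering a rigid
behavior by a long run whose probability decays at a small exponential
rate. Reductions from trees are standard in descriptive set theory,
and were used in ergodic theory by Foreman, Rudolph and Weiss (2011).

Section 2 fixes the notation and lists the results we quote. Section 3
states the entropy theorem, and Section 4 the two negative results.
Sections 5 to 9 contain the proofs.

\section{Definitions, notation and basic results}

A {\sl field} is a family $X=(X(v))_{v\in\Z^d}$ of random variables,
with values in a standard Borel space, whose law is translation
invariant. When $d=1$ we also call it a {\sl process}. We write
$X(\Lambda)$ for its restriction to $\Lambda\subset\Z^d$. Distances are
measured in the supremum norm, and $\N=\{1,2,\ldots\}$. Shannon entropy
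is denoted by $H$ and the entropy per site by $h(X)$, with natural
logarithms. For $c\in[0,1]$, $H(c)$ is the entropy of a Bernoulli
variable of parameter $c$.

The letter $A$ denotes a finite set with $|A|\ge2$, and ${\cal M}$ is
the compact space of translation invariant probability measures on
$A^{\Z^d}$, with the weak topology.

A discrete random variable is said to be {\sl determined} by
$Y(\Lambda)$ on the event that its conditional law given $Y(\Lambda)$
is a point mass. This event depends only on $Y(\Lambda)$.

\begin{defin}
  Let $X=\varphi(Y)$ be countable-valued, where $\varphi$ is
  measurable and commutes with translations. We call $X$ a {\it
  finitary factor} of $Y$ if, almost surely, $X(0)$ is determined by
  $Y(\Lambda)$ for some finite $\Lambda$. If a fixed $\Lambda$
  suffices, $X$ is a {\it local function} of $Y$. A {\it finitary
  isomorphism} is an invertible $\varphi$ which is finitary in both
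  directions. A measure $\mu\in{\cal M}$ {\it has a finitary coding}
  if it is the law of a finitary factor of an i.i.d.\ field.
\end{defin}

The i.i.d.\ field in the last sentence may take uncountably many
values. A field is {\sl Bernoulli} if it is measurably isomorphic to an
i.i.d.\ field, and {\sl finitarily Bernoulli} if it is finitarily
isomorphic to a countable-valued one.

\begin{ex}\label{ex:ips}
  Consider the particle system on $A^{\Z^d}$ in which each site, at
  rate one, takes the color $a$ with probability $p(a|\eta)$, where
  $\eta$ is the configuration seen from that site and $p$ is
  continuous. Let $V(k)$ be the $\ell^1$-ball of radius $k$, with
  $V(-1)=\emptyset$, and put
  $$\alpha(k)=\min_{w\in A^{V(k)}}\ \sum_{a\in A}\
  \inf_{\eta(V(k))=w}p(a|\eta).$$
  Galves, Garcia and L\"ocherbach (2008) prove that if
  \begin{equation}\label{eq:ggl}
    \sum_{k\ge0}|V(k)|\,\big(\alpha(k)-\alpha(k-1)\big)<1,
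  \end{equation}
  then the invariant measure is unique and has a finitary coding.
\end{ex}

We use the following four known results. The first two are Theorem 3.1
and a special case of Theorem 3.2 in Meyerovitch and Spinka (2024),
which extend Keane and Smorodinsky (1979) and Smorodinsky (1992). For
the last two see Ornstein and Weiss (1987).

\begin{itemize}
\item[(F1)] Two countable-valued finitely dependent processes on $\Z$
  with equal entropy are finitarily isomorphic. Applying this on each
  line parallel to the first axis, we see that two countable-valued
  i.i.d.\ fields on $\Z^d$ with equal entropy are finitarily
  isomorphic.
\item[(F2)] Let $W$ be a nonconstant countable-valued i.i.d.\ process,
  and let the indicator of $F\subset\Z$ be a finitary factor of $W$.
  Given $W$, let $Z'$ consist of independent fair bits on $F$ and of
  blanks elsewhere. Then $(W,Z')$ is finitarily isomorphic to $(W,Y)$,
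  where $Y$ is a finite-valued i.i.d.\ process independent of $W$.
\item[(F3)] (Shannon--McMillan.) If $X$ is finite-valued and ergodic
  and $\Lambda$ is a cube whose side tends to infinity, then with
  probability $1-o(1)$ the word $X(\Lambda)$ belongs to a set of {\sl
  typical} words, each of probability $\exp(-(h(X)+o(1))|\Lambda|)$.
\item[(F4)] (Rokhlin.) Let $V$ be a nonconstant finite-valued i.i.d.\
  field, $\Lambda$ a cube and $\eps>0$. There is a random set
  $\Gamma\subset\Z^d$, a local function of $V$, such that the cubes
  $v+\Lambda$, $v\in\Gamma$, are disjoint and cover the origin with
  probability at least $1-\eps$.
\end{itemize}

The usual Rokhlin lemma gives a measurable $\Gamma$. To make it local,
approximate the event $\{0\in\Gamma\}$ by a local event and delete all
points whose cubes overlap.

\section{Finitary coding without loss of entropy}

\begin{theo}\label{theo:entropy}
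  Suppose that $\mu\in{\cal M}$ has a finitary coding, and let $Y$ be a
  finite-valued i.i.d.\ field on $\Z^d$. Then $\mu$ is the law of a
  finitary factor of $Y$ if and only if $h(Y)\ge h(\mu)$.
\end{theo}

The content of the theorem is the case of equality. Nothing is assumed
about the source or the radius of the given coding.

\begin{cor}\label{cor:ips}
  Each of the following measures is the law of a finitary factor of an
  i.i.d.\ field with the same alphabet and the same entropy.
  \begin{enumerate}
  \item The invariant measure of a particle system satisfying
    (\ref{eq:ggl}).
  \item The Gibbs measure of the nearest-neighbor ferromagnetic Ising
    model on $\Z^d$ in zero field, whenever it is unique. This includes
    the critical temperature.
  \end{enumerate}
\end{cor}

\begin{rem}
  Theorem \ref{theo:entropy} answers Question 8.1 of Meyerovitch and
  Spinka (2024) for factor maps. By Gabor (2019), the map cannot in
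  general be a finitary isomorphism. We do not know whether it can
  always be chosen to have a measurable inverse.
\end{rem}

\section{Recognizing finitary factors}

A {\sl tree} is a set $T$ of finite sequences of elements of $\N$ which
is closed under taking initial segments. With the product topology the
trees form a compact metrizable space. A {\sl branch} of $T$ is an
infinite sequence all of whose initial segments lie in $T$. The set of
trees having a branch is complete analytic: it is analytic, and every
analytic subset of $\N^{\N}$ is its preimage under a continuous map. In
particular it is not Borel (Kechris, 1995, Theorem 27.1).

\begin{theo}\label{theo:tree}
  Let $d\ge1$ and $0<h<\log|A|$. There is a continuous map
  $T\mapsto\mu_T$ from trees to ${\cal M}$ such that every $\mu_T$ is
  Bernoulli with entropy $h$, and the following holds.
  \begin{itemize}
  \item[(a)] If $T$ has a branch, then $\mu_T$ is finitarily isomorphic
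    to every finite-valued i.i.d.\ field of entropy $h$.
  \item[(b)] If $T$ has no branch, then $\mu_T$ has no finitary coding.
  \item[(c)] If $T$ has no branch and $d=1$, then no finite-valued
    i.i.d.\ process of entropy $h$ is a finitary factor of $\mu_T$.
  \end{itemize}
\end{theo}

\begin{cor}\label{cor:borel}
  Let $Y$ be a finite-valued i.i.d.\ field with $0<h(Y)<\log|A|$. The
  following subsets of ${\cal M}$ are complete analytic, and hence not
  Borel:
  \begin{enumerate}
  \item the measures having a finitary coding;
  \item the finitarily Bernoulli measures;
  \item the measures finitarily isomorphic to $Y$;
  \item when $d=1$, the measures having $Y$ as a finitary factor.
  \end{enumerate}
  Moreover, every Borel set containing all finitarily Bernoulli
  measures contains a Bernoulli measure with no finitary coding. Every
  Borel set of measures having a finitary coding omits some finitarily
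  Bernoulli measure.
\end{cor}

\begin{rem}
  Items 3 and 4 answer Austin's two questions. The last part of the
  corollary shows that neither the blowing-up property nor any Borel
  strengthening of it is equivalent to the existence of a finitary
  coding. We make no such claim within the smaller class of Gibbs
  measures with continuous specifications.
\end{rem}

The last theorem solves the other problem of Gabor (2019). Together
with Theorem \ref{theo:entropy} it shows how differently the two
directions of coding behave. A process may be a finitary factor of an
i.i.d.\ process of the same entropy, and yet yield no i.i.d.\ process
at all through a finitary map.

\begin{theo}\label{theo:nofactor}
  There is a nonconstant process with values in $\{0,1\}$ which has a
  finitary coding, and all of whose i.i.d.\ finitary factors are
  constant.
\end{theo}

\section{Proof of Theorem \ref{theo:entropy}}

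The condition is necessary because factors do not increase entropy. For
the converse put $h=h(\mu)$. A factor of an i.i.d.\ field with zero
entropy is constant, so we may assume that $h>0$.

Add to $A$ a symbol $*$, meaning ``not yet decided''. For configurations
with values in $A\cup\{*\}$, write $x\preceq x'$ if $x'(v)=x(v)$
whenever $x(v)\ne*$.

\begin{defin}\label{def:partial}
  A {\it partial coding} is a pair $(Y,D)$, where $Y$ is a
  finite-valued i.i.d.\ field with $h(Y)<h$ and $D(Y)$ is a local
  function of $Y$ with values in $A\cup\{*\}$, with the following
  property. There are an i.i.d.\ field $U$ independent of $Y$ and a
  finitary factor $X=\varphi(Y,U)$ with law $\mu$ such that
  $D(Y)\preceq X$ almost surely.
\end{defin}

We shall build an increasing sequence of partial codings. The decisions
made by $D$ are kept forever, but $U$ and $\varphi$ are replaced at each
step. The following is a form of the marriage lemma.

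\begin{lem}\label{lem:forest}
  Let $\pi$ be a probability on a finite product
  ${\cal A}\times{\cal B}$. There is a probability $\pi'$ with the same
  marginals, whose support is contained in that of $\pi$ and meets every
  product ${\cal A}_0\times{\cal B}_0$ in at most
  $|{\cal A}_0|+|{\cal B}_0|$ points.
\end{lem}

\begin{proof}
  Among the probabilities with the given marginals and support inside
  that of $\pi$, choose one with minimal support. View the support as a
  bipartite graph. If it contained a cycle, we could alternately add and
  subtract a constant along the cycle until an edge disappears. So the
  graph is a forest, and each subgraph has no more edges than vertices.
\end{proof}

\begin{lem}\label{lem:refine}
  Let $(Y,D)$ be a partial coding and $0<\eps<1$. There are a
  finite-valued i.i.d.\ field $Y'$, independent of $Y$, and a partial
  coding $((Y,Y'),D')$ such that
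  $$D(Y)\preceq D'(Y,Y')\qquad\mbox{and}\qquad
  \P\big(D'(Y,Y')(0)=*\big)\le3\eps .$$
\end{lem}

\begin{proof}
  Let $U$ and $X=\varphi(Y,U)$ be as in Definition \ref{def:partial},
  and let $r$ be the radius of the rule $D$. Put $g=h-h(Y)>0$. We take
  $Y'=(R,V)$, where $R$ and $V$ are independent finite-valued i.i.d.\
  fields with
  $$h(R)>(1-\eps)g,\qquad h(V)>0,\qquad h(R)+h(V)<g .$$
  Then $h(Y,Y')<h$. Let $\Lambda\subset\Lambda^+$ be cubes whose sides
  tend to infinity, with $|\Lambda|/|\Lambda^+|\to1-\eps$. All terms
  $o(1)$ refer to this limit.

  {\it Step 1: a new coupling in a cube.} For $v\in\Lambda$, let
  $\xi(v)=X(v)$ if $X(v)$ is determined by $(Y,U)(\Lambda)$, and
  $\xi(v)=*$ otherwise. Since $\varphi$ is finitary, the expected
  proportion of stars in $\xi$ is $o(1)$. Let $\partial\Lambda$ be the
  set of sites of $\Lambda$ within distance $2r$ of its complement. The
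  pair
  $$\zeta=(\xi,Y(\partial\Lambda))$$
  is a finite-valued function of $(Y,U)(\Lambda)$. Let $\pi$ be the law
  of $(\zeta,Y(\Lambda))$. Every point $((\xi,y_\partial),y)$ of its
  support satisfies the following.
  \begin{itemize}
  \item[(i)] $y$ agrees with $y_\partial$ on $\partial\Lambda$.
  \item[(ii)] If the ball of radius $r$ around $v$ lies in $\Lambda$
    and $D(y)(v)\ne*$, then $\xi(v)=D(y)(v)$.
  \end{itemize}
  Let $\pi'$ be given by Lemma \ref{lem:forest}. Its support also
  satisfies (i) and (ii).

  With probability $1-o(1)$, the word $\xi$ is obtained from a typical
  word of $X$ by erasing $o(|\Lambda|)$ letters. Hence $\zeta$ lies with
  probability $1-o(1)$ in a set ${\cal A}_0$ of cardinality at most
  $\exp((h+o(1))|\Lambda|)$. Let ${\cal B}_0$ be the set of typical
  words $Y(\Lambda)$. As $h(Y)<h$, the support of $\pi'$ has at most
  $\exp((h+o(1))|\Lambda|)$ points in ${\cal A}_0\times{\cal B}_0$.

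  {\it Step 2: sampling the new coupling.} For each $y$, divide $[0,1]$
  into intervals $I_{y,\zeta}$ of lengths $\pi'(\zeta|y)$. Divide it also
  into intervals $J_\rho$ of lengths $\P(R(\Lambda^+)=\rho)$. Given
  $Y(\Lambda)=y$ and $R(\Lambda^+)=\rho$, choose a uniform point of
  $J_\rho$, and let $\zeta'$ be the label of the interval $I_{y,\zeta'}$
  containing it. Then $(\zeta',Y(\Lambda))$ has law $\pi'$. Call
  $(y,\rho)$ {\sl decisive} if $J_\rho$ lies in a single interval
  $I_{y,\zeta}$, up to endpoints. In that case $\zeta'$ is a function of
  $(y,\rho)$.

  We claim that $(Y(\Lambda),R(\Lambda^+))$ is decisive with probability
  $1-o(1)$. We may assume that $y$ and $\rho$ are typical and that
  $\zeta'\in{\cal A}_0$. If $(y,\rho)$ is not decisive, the interior of
  $J_\rho$ then contains an endpoint of a nondegenerate interval
  $I_{y,\zeta}$ with $(\zeta,y)\in{\cal A}_0\times{\cal B}_0$. By Step 1
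  there are at most $\exp((h+o(1))|\Lambda|)$ such pairs $(y,\rho)$.
  Each has probability
  $$\exp\Big(-\Big(h(Y)+\frac{h(R)}{1-\eps}+o(1)\Big)|\Lambda|\Big).$$
  The claim follows, because $h(Y)+h(R)/(1-\eps)>h$.

  {\it Step 3: a new finitary coding.} Apply (F4) to $V$ and
  $\Lambda^+$, obtaining $\Gamma$. Call the cubes $v+\Lambda$,
  $v\in\Gamma$, {\sl tiles}. A new independent i.i.d.\ field $U'$ of
  uniform variables supplies the additional randomness in what follows.

  In each tile, sample $\zeta'$ as in Step 2. Then sample
  $(\hat Y,\hat U)$ on the tile from the conditional law of
  $(Y,U)(\Lambda)$ given $\zeta=\zeta'$. Outside the tiles put
  $\hat Y=Y$, and sample $\hat U$ afresh with the law of $U$. Since
  $\zeta'$ has the law of $\zeta$, and different tiles use different
  variables, the conditional law of $(\hat Y,\hat U)$ given $V$ is the
  law of $(Y,U)$. Also $(\hat Y,\hat U)$ is computed from $(Y,Y',U')$ by
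  a rule of bounded radius. Therefore
  $$\hat X=\varphi(\hat Y,\hat U)$$
  has law $\mu$ and is a finitary factor of $(Y,Y',U')$. On each tile,
  $\hat X$ extends the first component $\xi'$ of $\zeta'$.

  Let us check that $D(Y)\preceq\hat X$. If the ball of radius $r$
  around a site lies in a tile, this follows at that site from (ii).
  Otherwise the ball meets the tiles only in their boundary layers. By
  (i), $Y=\hat Y$ on the ball, and we use $D(\hat Y)\preceq\hat X$.

  {\it Step 4: the new decisions.} Let $D'$ agree with $D$ wherever $D$
  is not a star. At the remaining sites let $D'$ equal $\xi'$ in tiles
  whose pair is decisive, and $*$ elsewhere. This is a local function of
  $(Y,Y')$, and $D(Y)\preceq D'(Y,Y')\preceq\hat X$. The origin lies
  outside the tiles with probability at most $2\eps+o(1)$. By Steps 1
  and 2, it lies in a tile and carries a star with probability $o(1)$.
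  So a large enough $\Lambda$ gives the lemma.
\end{proof}

Since $\mu$ has a finitary coding, a constant field together with
$D_0\equiv*$ is a partial coding. Apply Lemma \ref{lem:refine}
repeatedly, with $\eps\to0$. We get independent finite-valued i.i.d.\
fields $Y^1,Y^2,\ldots$ with $\sum_nh(Y^n)\le h$, and partial codings
$((Y^1,\ldots,Y^n),D_n)$ with $D_1\preceq D_2\preceq\cdots$ and
$\P(D_n(0)=*)\to0$.

The limit of the $D_n$ is an $A$-valued field. Its law is $\mu$, because
$D_n$ is extended both by this limit and by a field of law $\mu$. It is
a finitary factor of the i.i.d.\ field $Y^\infty=(Y^1,Y^2,\ldots)$,
because each site is decided by one of the local rules $D_n$.

The variable $Y^\infty(0)$ has entropy at most $h$, so it almost surely
takes values in a countable set. If $h(Y)\ge h$, then by (F1) the field
$Y$ is finitarily isomorphic to the product of $Y^\infty$ with an
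independent i.i.d.\ field of entropy $h(Y)-h(Y^\infty)$. Composing the
two maps proves the theorem. \hfill $\square$

\section{The process attached to a tree}\label{sec:process}

In this section $d=1$. The process will be an i.i.d.\ process in which
some fair bits are subjected to rare parity equations. Each equation
involves one bit from each of $k$ levels, and the law does not indicate
which of these bits is computed from the others. A finitary coding has
to make such a choice for every equation. We arrange that it can do so
exactly when the tree has a branch.

\subsection*{Slots and levels}

Call two letters of $A$ zero and one, and consider the words
$$w_0=0001101,\qquad w_1=0001011 .$$
Two distinct occurrences of these words never overlap. Let $\Xi$ be an
i.i.d.\ process whose marginal has full support in $A$. A {\sl slot} is
a site at which $w_0$ or $w_1$ begins, and its {\sl bit} is $0$ or $1$
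accordingly. Let $\Xi^\circ$ be obtained by blanking the fifth and sixth
letters of each occurrence. Exchanging $w_0$ and $w_1$ at a slot
preserves both the probability and $\Xi^\circ$. So the bits are
independent and fair given $\Xi^\circ$, and
$h(\Xi)=h(\Xi^\circ)+q\log2$, where $q$ is the density of slots.

By perturbing a fully supported marginal of entropy $h$ slightly toward
the uniform one, we can choose $\Xi$ so that
$$h(\Xi)=h+\Delta\log2,\qquad 0<\Delta<q/2 .$$
The {\sl level} of a slot is $\max(0,G-G_0)$, where $G$ is the distance
to the next slot. Here $G_0\ge7$ is a constant so large that level $0$
has density greater than $q/2$. Every level has positive density. For
$j\ge1$ put
$$\eps_j=10^{-4}\,2^{-j},$$
and choose $\ell_j$ so that an interval of length $\ell_j$ contains a
slot of level $j$ with probability at least $1-\eps_j$.

The process $\Xi^\circ$ is finitely dependent and nonconstant, so its
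entropy is positive. Choose numbers $c_{j,s}\in(0,1/2)$, for
$j,s\in\N$, with
\begin{equation}\label{eq:c}
  2c_{j,s}(\ell_j+2s)\le\eps_j,\qquad
  \sum_{j,s}H(c_{j,s})<h(\Xi^\circ).
\end{equation}
Let $W$ be the i.i.d.\ process made of independent Bernoulli processes
$M^{j,s}$ with parameters $c_{j,s}$, and of one more independent
finite-valued i.i.d.\ process chosen so that $h(W)=h(\Xi^\circ)$. It is
countable-valued. We identify $W$ and $\Xi^\circ$ through a finitary
isomorphism given by (F1). The slots and their levels are then finitary
factors of $W$.

\subsection*{Schemes and signals}

A {\sl scheme} is a pair $({\bf s},\sigma)$, where
${\bf s}=(s_1,\ldots,s_k)\in\N^k$ with $k\ge2$, and
$\sigma\in\{0,1\}$. Number the schemes by $e=1,2,\ldots$ To the scheme
$e$ we attach an integer $n=n_e$ and consecutive intervals
$I_1,\ldots,I_k$ of $\Z$, the first one starting at $0$. The interval
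$I_j$ consists of $n$ {\sl cells} of length $\ell_j+2\sigma s_j$. The
middle $\ell_j$ sites of its $i$th cell form the {\sl window}
$K_{j,i}$. Put $L_e=\sum_j|I_j|$ and $u_e=(1-c_{1,s_1})^{n}$.

We choose the $n_e$ successively, so large that $|I_1|$ is strictly
increasing in $e$ and
\begin{equation}\label{eq:n}
  n\ge\max(e,s_1,\ldots,s_k),\qquad
  c_{1,s_1}^2\ge\exp(-10^{-4}n),\qquad
  L_eu_e\le2^{-e}\eps_k\Delta .
\end{equation}

The {\sl signal} $(e,v)$ occurs if $M^{j,s_j}$ vanishes on $v+I_j$ for
each $j\le k$, and $M^{1,s_1}$ equals $1$ at the two sites adjacent to
$v+I_1$. By (\ref{eq:c}), (\ref{eq:n}) and the bound
$1-c\ge\exp(-2c)$,
\begin{equation}\label{eq:signal}
  \exp(-2\cdot10^{-4}n)\ \le\ \P\big(\mbox{$(e,v)$ occurs}\big)\ \le\ u_e .
\end{equation}
Nothing so far depends on a tree.

\subsection*{Equations}

Fix a tree $T$. Call ${\bf s}=(s_1,\ldots,s_k)$, and the two schemes
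built on it, {\sl dead} if $T$ contains no $(t_1,\ldots,t_k)$ with
$t_j\le s_j$ for all $j$.

\begin{lem}\label{lem:konig}
  If $\tau$ is a branch of $T$, every dead ${\bf s}$ has $s_j<\tau_j$
  for some $j$. If $T$ has no branch, every $\tau\in\N^\N$ has a dead
  initial segment of length at least $2$.
\end{lem}

\begin{proof}
  The first assertion is immediate. For the second, the sequences of $T$
  which are bounded coordinatewise by $\tau$ form a finitely branching
  tree without a branch. By K\"onig's lemma it is finite.
\end{proof}

Suppose that $e$ is dead and that the signal $(e,v)$ occurs. Let
$i\le n$ be such that, for each $j\le k$, the window $v+K_{j,i}$
contains a slot of level $j$, and take the first such slot in each
window. The signal then {\sl proposes} its $i$th {\sl equation}, which
says that the bits of these $k$ slots have even sum. A proposed equation
of scheme $e$ is {\sl active} if it shares no slot with another proposed
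equation of a scheme $e'\le e$.

Active equations involve pairwise disjoint sets of slots. Only finitely
many signals can interfere with a given equation. Hence, for fixed
$(e,v,i)$, a finite part of $W$ almost surely determines whether the
equation is active and which slots it involves. By (\ref{eq:n}) and
(\ref{eq:signal}), the density $\delta_T$ of active equations is at most
$\Delta$.

To keep the entropy constant we {\sl freeze} a set of slots of level $0$
of density $\Delta-\delta_T$. We take those slots $v$ of level $0$ at
which $\sum_{i\ge1}2^{-i}M^{1,1}(v+i)$ is below a suitable threshold.
This sum has no atoms. So the threshold exists, and the frozen set is a
finitary factor of $W$.

Given $W$, we now assign new bits $Z$ to the slots. Frozen slots get the
bit $0$. The slots of each active equation get a uniformly chosen vector
with even sum. Every other slot gets a fair bit. All these choices are
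independent. Let $X$ be obtained from $\Xi^\circ$ by filling the blanks
according to $Z$, and let $\mu_T$ be its law. Filling the blanks creates
no new slot, so $X$ is finitarily isomorphic to $(W,Z)$.

Each equation has one slot of each level $1,\ldots,k$, and $k\ge2$.
Consequently,
\begin{equation}\label{eq:fair}
  \mbox{given $W$, the bits of level $1$ are independent and fair.}
\end{equation}

\begin{lem}\label{lem:basic}
  The measure $\mu_T$ is Bernoulli, has entropy $h$, and depends
  continuously on $T$.
\end{lem}

\begin{proof}
  Delete the frozen bits and the bit of level $1$ of each active
  equation. Given $W$, the remaining bits are independent and fair, and
  they determine $Z$. They have density $q-\Delta$. So the entropy is
  $h(\Xi^\circ)+(q-\Delta)\log2=h$. Also $X$ is a factor of an i.i.d.\
  process, hence Bernoulli (Ornstein, 1974).

  Whether a scheme is dead depends on finitely many nodes of $T$.
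  Suppose that two trees have the same dead schemes among the first $m$.
  Then they give the same active equations of these schemes. For each
  tree, the other equations involve a set of slots of density at most
  $2^{-m}$. The two frozen sets are nested, and their densities differ
  by at most $2^{-m}$. So the two processes can be coupled to differ on
  a set of density $O(2^{-m})$.
\end{proof}

\subsection*{The process conditioned on a signal}

Let $\Q_e$ be the law of $(W,Z)$ conditioned on the signal $(e,0)$. The
next lemma says that, when $s_j$ is large, this conditioning cannot be
seen locally in $I_j$.

\begin{lem}\label{lem:local}
  Fix $T$, $j\ge1$, $\eta>0$ and a finite-valued finitary factor $\Phi$
  of $X$. There is $\tau_j$ with the following property. For every
  scheme $e$ with $k\ge j$ and $s_j\ge\tau_j$, and every $v\in I_j$ at
  distance at least $\sqrt n$ from the ends of $I_j$, the laws of
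  $\Phi(v)$ under $\Q_e$ and $\P$ are within $\eta$ in total variation.
\end{lem}

\begin{proof}
  Choose $r$ so that $(W,Z)$ on $[v-r,v+r]$ determines $\Phi(v)$ with
  $\P$-probability at least $1-\eta/8$. Any proper subset of the bits of
  an equation is independent and fair. So the conditional law of $Z$ on
  $[v-r,v+r]$, given $W$, depends only on the slots, the frozen slots
  and the active equations lying entirely in this interval. An equation
  of scheme $e'$ has diameter at least $n_{e'}\ge e'$, so only finitely
  many equations are candidates. Hence there is $r'\ge r$ such that $W$
  on $[v-r',v+r']$ determines this conditional law with
  $\P$-probability at least $1-\eta/8$.

  The conditional law of $Z$ given $W$ is the same under $\Q_e$ and
  $\P$. As $\Q_e$ is absolutely continuous with respect to $\P$,
  whatever is determined under $\P$ is determined in the same way under
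  $\Q_e$. If $s_j$ is large, then $\sqrt n>r'+1$ by (\ref{eq:n}). On
  $[v-r',v+r']$ the conditioning then only forces $M^{j,s_j}$ to vanish.
  So the two laws of $W$ on this interval are within $(2r'+1)c_{j,s_j}$.
  By (\ref{eq:c}), this is less than $\eta/8$ for large $s_j$.
\end{proof}

Let $b_j(v)$ be the bit of the first slot of level $j$ in
$[v,v+\ell_j)$, or $0$ if there is none. This is a finitary factor of
$X$. For a given scheme, let $v_{j,i}$ be the left end of $K_{j,i}$, and
put
$$S_i=\sum_{j=1}^k b_j(v_{j,i})\pmod 2,\qquad 1\le i\le n .$$

\begin{lem}\label{lem:hold}
  Fix $T$. There is $\tau^0\in\N^\N$ such that the following holds for
  every dead scheme $e$ with $s_j\ge\tau^0_j$ for all $j\le k$. Under
  $\Q_e$, for each $j$, the expected number of windows $K_{j,i}$ with no
  slot of level $j$ is at most $2\eps_jn$, and
  \begin{equation}\label{eq:hold}
    \sum_{i=1}^n\Q_e(S_i=1)\le4\cdot10^{-4}\,n .
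  \end{equation}
\end{lem}

\begin{proof}
  The first assertion follows from the choice of $\ell_j$ and from Lemma
  \ref{lem:local}, since only $O(\sqrt n)$ cells are near the ends of
  $I_j$ and $n\ge s_j$.

  Next, every signal $(e',v')\ne(e,0)$ has $\Q_e$-probability at most
  $u_{e'}$. Indeed, with primes referring to $e'$, it requires $v'+I_1'$
  to be a maximal run of zeros of $M^{1,s_1'}$. If $s_1'\ne s_1$, this
  process is not affected by the conditioning. If $s_1'=s_1$, this run
  differs from $I_1$ in length or in position. It must then avoid $I_1$
  and the two adjacent sites, and elsewhere $M^{1,s_1}$ is not affected.

  Another proposed equation can use a slot of level $j$ in $K_{j,i}$
  only if it comes from a signal $(e',v')\ne(e,0)$ with $k'\ge j$. For
  given $e'$, there are at most $2L_{e'}$ possible values of $v'$. By
  (\ref{eq:n}), this event has $\Q_e$-probability at most
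  $\sum_{e':\,k'\ge j}2L_{e'}u_{e'}\le2\eps_j$.

  Thus the expected number of $i$ for which the $i$th equation of
  $(e,0)$ is either not proposed or not active is at most
  $n\sum_j4\eps_j$. For all other $i$ we have $S_i=0$.
\end{proof}

\section{Proof of Theorem \ref{theo:tree}}

For $d=1$ we use the measures of Section \ref{sec:process}. For $d\ge2$
we place independent copies of the one-dimensional process on the lines
parallel to the first axis. Lemma \ref{lem:basic} carries over, since an
isomorphism can be applied on each line separately. For the same reason
it suffices to prove (a) when $d=1$.

\medskip

{\bf Proof of (a).} Let $\tau$ be a branch of $T$. For each dead
${\bf s}$, let $j({\bf s})$ be the first $j$ with $s_j<\tau_j$, which
exists by Lemma \ref{lem:konig}. In each active equation, call the slot
of level $j({\bf s})$ {\sl dependent}. Let $F$ be the set of slots that
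are neither dependent nor frozen.

We claim that $F$ is a finitary factor of $W$. Let $u$ be a slot of
level $j\ge1$. Suppose that it is the dependent slot of an equation of a
signal $(e,v)$. Then $s_j<\tau_j$, and $u$ lies in the interval $v+I_j$.
This interval has length at least $n_e\ge e$, and $M^{j,s_j}$ vanishes
on it. Now there are only finitely many processes $M^{j,s}$ with
$s<\tau_j$, and in each of them the run of zeros through $u$ is almost
surely finite. After reading these runs we have a bound on $e$, and so
finitely many equations remain to be examined. This proves the claim. It
also shows that the equation of a dependent slot can be found from a
finite part of $W$.

Let $Z'$ be the restriction of $Z$ to $F$, with blanks elsewhere. Given
$W$, its bits are independent and fair. The bit of a dependent slot is
the sum modulo $2$ of the other bits of its equation, and their slots
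lie in $F$. Therefore $(W,Z)$ and $(W,Z')$ are finitarily isomorphic.
Assertion (a) now follows from (F2) and (F1).

\medskip

{\bf Proof of (b).} Suppose that $T$ has no branch and that the field is
a finitary factor of an i.i.d.\ field $U$ on $\Z^d$. We work with the
copy of $X$ on the first axis. Choose $\tau_j\ge\tau_j^0$ so large that,
with probability at least $1-\eps_j$, the bit $b_j(v)$ is determined by
$U$ in the ball of radius $\tau_j$ around $v$. Put
$\tilde b_j(v)=b_j(v)$ when this happens, and $\tilde b_j(v)=0$
otherwise.

By Lemma \ref{lem:konig}, some ${\bf s}=(\tau_1,\ldots,\tau_k)$ with
$k\ge2$ is dead. Consider the scheme $e=({\bf s},1)$. The balls of
radius $\tau_j$ around the points $v_{j,i}$ project into distinct cells,
so they are pairwise disjoint. Let $E_i$ be the event that one of the
bits $b_j(v_{j,i})$, $j\le k$, is not determined in its ball, or that
$\sum_j\tilde b_j(v_{j,i})$ is even. The events $E_1,\ldots,E_n$ are
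independent, and $\{S_i=0\}\subset E_i$.

The bit $\tilde b_1(v_{1,i})$ is independent of the other terms of the
sum. By (\ref{eq:fair}), it equals $0$ with a probability within
$2\eps_1$ of $1/2$. Hence
$\P(E_i)\le1/2+2\eps_1+\sum_j\eps_j\le0.51$. Let $E$ be the event that
$S_i=0$ for at least $0.9\,n$ values of $i$. Hoeffding's inequality
gives
$$\P(E)\le\exp(-2(0.39)^2n)\le\exp(-0.3\,n).$$
On the other hand, $\Q_e(E)\ge0.9$ by (\ref{eq:hold}) and Markov's
inequality. So (\ref{eq:signal}) gives
$$\P(E)\ge0.9\exp(-2\cdot10^{-4}n).$$
These two bounds are incompatible for every $n\ge1$.

\medskip

{\bf Proof of (c).} Suppose that $T$ has no branch and that $Y$ is a
finite-valued i.i.d.\ finitary factor of $X$, with marginal $p$ and
entropy $h$. Consider schemes with $\sigma=0$, so that $|I_j|=n\ell_j$.
Write $H_e$ and $\E_e$ for entropy and expectation under $\Q_e$, and put
$$V_j=(Y,b_j)(I_j),\qquad
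C_j=\sum_{v\in I_j}\E_e\big[-\log p(Y(v))\big].$$

The process $(Y,b_j)$ is a finite-valued finitary factor of $X$, so its
entropy is at most $h$. Choose $m$ so that its blocks of length $m$ have
entropy at most $(h+\eps_j/(2\ell_j))m$ under $\P$. Cut $I_j$ into such
blocks. Lemma \ref{lem:local} applies to all of them, apart from
$O(\sqrt n+m)$ sites near the ends. By subadditivity and continuity of
entropy, there is $\tau_j\ge\tau_j^0$ such that $s_j\ge\tau_j$ implies
$$H_e(V_j)\le(h+\eps_j/\ell_j)|I_j|,\qquad
C_j\ge(h-\eps_j/\ell_j)|I_j| .$$
In particular,
\begin{equation}\label{eq:cross}
  C_j\ge H_e(V_j)-2\eps_jn .
\end{equation}

Take a dead ${\bf s}=(\tau_1,\ldots,\tau_k)$ with $k\ge2$, and the
scheme $e=({\bf s},0)$. Let $I=I_1\cup\cdots\cup I_k$. The relative
entropy of the law of $Y(I)$ under $\Q_e$, with respect to its law under
$\P$, is $\sum_jC_j-H_e(Y(I))$. By (\ref{eq:signal}), it is at most
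$2\cdot10^{-4}n$. Since $Y(I)$ is a function of $(V_1,\ldots,V_k)$,
(\ref{eq:cross}) gives
\begin{equation}\label{eq:total}
  \sum_{j=1}^kH_e(V_j)-H_e(V_1,\ldots,V_k)\le4\cdot10^{-4}n .
\end{equation}

The left side is the relative entropy of the joint law of the $V_j$ with
respect to the product of their marginals. It can only decrease when
each $V_j$ is replaced by the vector $\beta_j=(b_j(v_{j,i}))_{i\le n}$,
which is a function of $V_j$. The vector $\beta_1$ is a function of
$S=(S_i)_{i\le n}$ and $\beta_2,\ldots,\beta_k$. So the left side of
(\ref{eq:total}) is at least
$$\sum_{j=1}^kH_e(\beta_j)-H_e(\beta_1,\ldots,\beta_k)
\ \ge\ H_e(\beta_1)-H_e(S).$$
By (\ref{eq:fair}) and Lemma \ref{lem:hold},
$H_e(\beta_1)\ge(1-2\eps_1)n\log2$. By (\ref{eq:hold}) and concavity,
$H_e(S)\le nH(4\cdot10^{-4})\le0.01\,n$. The difference exceeds
$0.6\,n$, which contradicts (\ref{eq:total}). \hfill $\square$

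\section{Proof of Theorem \ref{theo:nofactor}}

{\it The process.} For each $k\ge1$ we first define a process $Z^k$ with
alphabet $\{0,1\}^k$, modeled on the example of Gabor (2019). Put
$\theta_k=4^{-k-2}$. Let $\Pi_k\subset\Z$ contain each site
independently with probability $\theta_k^2$. Its consecutive points
divide $\Z$ into intervals $[v,v+\ell)$. Choose $m_k$ so that the
interval containing the origin has length at least $m_k$ with
probability at most $\theta_k$.

Fix a list $(z_{k,\ell})_{\ell\ge1}$ of nonempty finite words over
$\{0,1\}^k$ in which every such word appears infinitely often. Let
$\tilde Z^k$ be an independent i.i.d.\ process of uniform letters. On
intervals of length $\ell<m_k$ put $Z^k=\tilde Z^k$. Fill each interval
of length $\ell\ge m_k$ by repeating $z_{k,\ell}$ from its left end,
truncating the last copy.

Take these processes independent for different $k$. Let $\Pi\subset\Z$
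be a further independent set, containing each site independently with
probability $1/2$. Whenever $v$ and $v+k$ are consecutive points of
$\Pi$, put
$$X([v,v+k))=Z^k(v).$$
The process $X$ is nonconstant. It has a finitary coding: to find
$X(0)$, one locates one interval of $\Pi$ and then one interval of the
corresponding $\Pi_k$.

\medskip

{\it Every finitary factor is correlated with some $Z^k$.} Suppose that
$Y$ is a nonconstant i.i.d.\ finitary factor of $X$. We may assume that
it takes values in $\{0,1\}$, with mean $p\in(0,1)$. After shifting $Y$,
there are $k$ and distinct words $x_0,x_1\in\{0,1\}^k$ such that
$X([0,k))=x_i$ implies $Y(0)=i$ almost surely. Write $Z=Z^k$,
$\tilde Z=\tilde Z^k$ and $\theta=\theta_k$. Let $f$ equal $1$ at $x_1$,
$-1$ at $x_0$ and $0$ elsewhere. We claim that
\begin{equation}\label{eq:corr}
  \E\big[f(Z(0))(Y(0)-p)\big]\ge4\theta .
\end{equation}

Let $E$ be the event that $0$ and $k$ are consecutive points of $\Pi$.
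On $E$, the variable in (\ref{eq:corr}) equals $1-p$ if $Z(0)=x_1$,
equals $p$ if $Z(0)=x_0$, and vanishes otherwise. So $E$ contributes at
least $2^{-k-1}(2^{-k}-\theta)\ge7\theta$. Outside $E$, the process $X$
does not depend on $\tilde Z(0)$, and therefore
$\E[f(\tilde Z(0))(Y(0)-p);E^c]=0$. Replacing $\tilde Z(0)$ by $Z(0)$
changes this expectation by at most $2\theta$. This proves
(\ref{eq:corr}).

\medskip

{\it A large deviation which is too likely.} Let $U$ be the i.i.d.\
process formed by $\Pi$ and all the $(\Pi_j,\tilde Z^j)$ with $j\ne k$.
It is independent of $(\Pi_k,\tilde Z)$, and $Y$ is a finitary factor of
$(Z,U)$. For $0\le v<n$, let $t_v=f(Z(v))(Y(v)-p)$ if $Y(v)$ is
determined by $(Z,U)$ on $[0,n)$, and $t_v=-1$ otherwise. The sum
$\Sigma=\sum_{v<n}t_v$ is a function of $(Z,U)$ on $[0,n)$, and
$$\Sigma\le\sum_{v<n}f(Z(v))(Y(v)-p).$$
By (\ref{eq:corr}), we can fix $n$ so large that
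$\E\Sigma\ge3\theta n$. Then there is a word $z$ of length $n$ with
$\E[\Sigma\,|\,Z([0,n))=z]\ge3\theta n$.

Take a large $\ell\ge m_k$ with $z_{k,\ell}=z$, and put
$N=n\lfloor\ell/n\rfloor$. The points $0$ and $\ell$ are consecutive in
$\Pi_k$ with probability $\theta^4(1-\theta^2)^{\ell-1}$. Given this
event, $Z$ repeats $z$ on $[0,N)$. The translates of $\Sigma$ by
$0,n,\ldots,N-n$ are then i.i.d., with mean at least $3\theta n$. By the
law of large numbers, for large such $\ell$,
$$\P\Big(\sum_{v=0}^{N-1}f\big(z(v\bmod n)\big)(Y(v)-p)\ge2\theta N\Big)
\ \ge\ \frac12\,\theta^4\exp(-2\theta^2\ell).$$
The coefficients in this sum are deterministic and $Y$ is i.i.d. By
Hoeffding's inequality, the same probability is at most
$\exp(-8\theta^2N)$. Letting $\ell\to\infty$ gives a contradiction.
\hfill $\square$

\section{Proofs of Corollaries \ref{cor:ips} and \ref{cor:borel}}

{\bf Proof of Corollary \ref{cor:ips}.} The first measure has a finitary
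coding by Example \ref{ex:ips}. The second has one by van den Berg and
Steif (1999); for the critical temperature see also the introduction of
Meyerovitch and Spinka (2024). Every number in $[0,\log|A|]$ is the
entropy of an $A$-valued i.i.d.\ field, so Theorem \ref{theo:entropy}
applies. \hfill $\square$

\medskip

{\bf Proof of Corollary \ref{cor:borel}.} A finitary map between
finite-valued fields is described by a list of finite patterns, each
with the output letter it determines. Such lists form a Polish space.
The statements that a list defines a map $\mu$-almost everywhere, that
this map sends $\mu$ to $\nu$, and that two such maps are inverse to each
other are Borel in the lists and the measures. Indeed, they involve only
the probabilities of countable unions of cylinders.

In item 1 the source can be taken to be the uniform i.i.d.\ field on $A$,
by Theorem \ref{theo:entropy}. In item 2 the i.i.d.\ field can be taken
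$A$-valued, by (F1). So each of the four sets is the projection of a
Borel set, and is analytic. By Theorem \ref{theo:tree}, its preimage
under the continuous map $T\mapsto\mu_T$ is the set of trees having a
branch. Hence it is complete analytic.

Finally, let ${\cal P}\subset{\cal M}$ be Borel. The set
$\{T:\mu_T\in{\cal P}\}$ is Borel, so it differs from the set of trees
having a branch. If ${\cal P}$ contains all finitarily Bernoulli
measures, it must therefore contain $\mu_T$ for some tree with no
branch. If all measures in ${\cal P}$ have a finitary coding, it must
omit $\mu_T$ for some tree with a branch. \hfill $\square$

\end{document}
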